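# Ricci flow near Poincaré–Einstein metrics: stability without decay, and Einstein metrics with measurable conformal infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that strictly stable Poincaré–Einstein metrics of dimension at least four are stable under Ricci flow for all uniformly small perturbations, with no condition at infinity. The flow converges whenever the initial metric has a measurable boundary value. This removes the $L^2$ hypothesis from Bahuaud's stability theorem and answers a question of Bamler for real hyperbolic space. It also extends the Graham–Lee existence theorem to bounded measurable conformal structures.

## 1. Results

Let $\overline M$ be a compact connected manifold of dimension $n+1\ge4$, with interior $M$, boundary $N$ and boundary defining function $\rho$. Let $h$ be a smooth metric on $M$ with $\mathrm{Ric}_h=-nh$, such that $\bar h=\rho^2h$ extends to a $C^2$ metric on $\overline M$. Put $\hat h=\bar h|_{TN}$. Norms, derivatives and integrals refer to $h$ unless indicated otherwise.

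The normalized Ricci–DeTurck flow is
$$\partial_tg=-2(\mathrm{Ric}_g+ng)+\mathcal L_Wg,\qquad W^k=g^{ij}\big(\Gamma(g)-\Gamma(h)\big)^k_{ij}.\tag{1}$$
Its linearization at $h$ is $L=\Delta+2\mathring R$, where $\mathring Rh=\mathrm{Ric}_h$. We assume that $h$ is *strictly stable*: for some $\lambda>0$,
$$-\int\langle Lk,k\rangle\ge\lambda\int|k|^2$$
for all compactly supported symmetric 2-tensors $k$. Hyperbolic space is strictly stable. So are the $\eta$-admissible metrics of Bahuaud's theorem, by the estimate in [1, §6].

### Previous results

* Bahuaud [1], following Schnürer–Schulze–Simon [14], proved that (1) converges to an $\eta$-admissible $h$ if $\|g_0-h\|_{L^2}^2\le K$ and $\sup|g_0-h|\le\epsilon(n,K)$. Hu–Ji–Shi [7] extended this to all strictly stable $h$.
* Kröncke–Yudowitz [9] weakened the hypothesis on $h$, for perturbations small in $L^2\cap L^\infty$. Li–Yin [12] and Qing–Shi–Wu [13] instead assume decay or integrability of a curvature error.
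* On hyperbolic space, the weakest decay hypothesis I know of is Bamler's [3]: $g_0-h=h_1+h_2$, where $|h_1|\le\epsilon/(1+r)$, $r$ is the distance to a point, and $h_2$ is small in $L^q\cap L^\infty$ for some $q<\infty$. He asks [3, §1.1] whether uniform closeness alone gives long-time existence, and under what assumptions the flow converges to an Einstein metric.
* Einstein fillings of $C^{2,\alpha}$-small perturbations of the conformal infinity are due to Graham–Lee [5], Biquard [4] and Lee [11]. Bahuaud–Lee [2] reached $C^{1,1}$-small perturbations of the round sphere.

### New results

Fix a collar of $N$. Let $\bar g$ be a bounded measurable field of inner products on $T\overline M|_N$, extended constantly along the collar. A metric $g$ has *boundary value* $\bar g$ if
$$\lim_{r\to0}\frac1r\int_{\{\rho<r\}}|\rho^2g-\bar g|^2_{\bar h}\,dv_{\bar h}=0 .$$
Its *conformal infinity* is then the measurable conformal class of $\bar g|_{TN}$.

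**Theorem A.** There are constants $\epsilon>0$ and $C_k$, depending only on $h$, with the following property. Let $g_0$ be a continuous metric on $M$ with $\epsilon_0:=\sup|g_0-h|\le\epsilon$. Then (1) has a solution on $[0,\infty)$ starting at $g_0$, smooth for $t>0$, and:

**(a)** $\sup|g(t)-h|\le C_0\epsilon_0$ for $t\ge0$, and $\|g(t)-h\|_{C^k}\le C_k\epsilon_0$ for $t\ge1$.

**(b)** $\sup_M|\mathrm{Ric}_{g(t)}+ng(t)|\to0$. On each compact set $\Omega$,
$$|\mathrm{Ric}_{g(t)}+ng(t)|\le C_\Omega\,\epsilon_0\,t^{-1/2}\qquad(t\ge1).$$
On hyperbolic space this bound holds on the whole manifold.

**(c)** If $g_0$ has a boundary value, with conformal infinity $\mathfrak c$, then $g(t)$ converges in $C^\infty_{\rm loc}$ to an Einstein metric $g_{\mathfrak c}$. The limit depends only on $\mathfrak c$, has conformal infinity $\mathfrak c$, and satisfies $W=0$. In particular $g_{[\hat h]}=h$.

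**(d)** If $\rho^2g_0$ is continuous on $\overline M$, then so is $\rho^2g_{\mathfrak c}$, and the convergence is uniform in every $C^k$.

**(e)** If $g_0-h\in L^2$, then $\|g(t)-h\|_{C^k}\le C_ke^{-\lambda t/2}\|g_0-h\|_{L^2}$ for $t\ge2$.

Moreover, there are smooth $g_0$ arbitrarily close to $h$ for which $g(t)$ does not converge.

**Theorem B.** Let $\gamma$ be a measurable metric on $N$ with $\|\gamma-\hat h\|_{L^\infty}$ sufficiently small. There is exactly one smooth metric $g$ with conformal infinity $[\gamma]$ satisfying $\mathrm{Ric}_g=-ng$, $W=0$ and $\sup|g-h|\le\epsilon$. It obeys $\|g-h\|_{C^k}\le C_k\|\gamma-\hat h\|_{L^\infty}$. If $\gamma$ is continuous, then $\rho^2g$ is continuous on $\overline M$.

By (a) and (b), the flow always subconverges to Einstein metrics. Part (e) gives Bahuaud's stability theorem with $\epsilon$ independent of $K$. Bamler's perturbations have the same boundary value as $h$, so they fall under (c). We do not treat dimension three, which [3, 7] include, or the complex hyperbolic case of Bamler's question.

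The difficulty is that constant trace-free deformations of horospheres, the "cusp deformations" of [3], are not damped by $L$. Quadratic errors could therefore accumulate. We change the gauge so that horospherical coordinates solve the heat equation. Bochner's formula then shows that the undamped component is forced only by squares of quantities that a Lyapunov function dissipates.

## 2. Preliminaries

The metric $h$ has positive injectivity radius, $|d\rho|_{\bar h}=1$ on $N$, and its curvature differs from constant curvature $-1$ by $O(\rho)$ [11]. Since $h$ is Einstein, all derivatives of its curvature are bounded.

We use the maximum principle for bounded functions, and the following standard parabolic facts (see [15], [14, §2], [3, §2]).

**(S1)** For small $\epsilon_0$, (1) has a solution on $[0,1]$, continuous up to $t=0$, with $|\nabla^k(g-h)|\le C_k\epsilon_0t^{-k/2}$ for $k\ge0$.

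**(S2)** Put $u=g^{-1}-h^{-1}$. Consider a system $\partial_tu=g^{ij}\nabla_i\nabla_ju+f(p,u,\nabla u)$, where $f$ is uniformly smooth, at most quadratic in $\nabla u$, and $f(p,0,0)=0$. Data with $\|u(0)\|_{C^k}\le C_k\epsilon_0$ give a unique solution with bounded derivatives, which is $O(\epsilon_0)$ for $t\le1$. For small $\delta\ge\epsilon_0$, it continues as long as $\sup|u|\le\delta$, and then $\|u(t)\|_{C^k}\le C_k'\delta$. We call a solution with these bounds a *$\delta$-solution*.

**(S3)** The difference of two $\delta$-solutions solves a linear parabolic system. Its $C^k$ norm on a unit ball at time $T$ is bounded by a constant times its $L^2$ norm on the doubled ball over $[T-1,T]$. The same holds for $\partial_tu$.

The next lemma uses Lee's eigenfunction [10].

**Lemma 1.** There is a smooth function $s$ with $e^s=\rho^{-1}+O(1)$ such that $ds$ and all its derivatives are bounded. The tensors
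$$|ds|^2-1,\qquad \nabla^2s-(h-ds^2),\qquad \mathrm{Rm}-\mathrm{Rm}_{-1}$$
are $O(e^{-s/2})$, together with all their derivatives.

*Proof.* The conformal change formula gives
$$\nabla^2\rho^{-1}=\rho^{-1}|d\rho|^2_{\bar h}\,h-\rho^{-2}\bar\nabla^2\rho.$$
Hence $\nabla^2\rho^{-1}-\rho^{-1}h$ is bounded, and its trace $q$ is bounded in $C^1$. Let $\psi$ be the bounded solution of $(\Delta-n-1)\psi=-q$. It is bounded in $C^2$.

Then $f=\rho^{-1}+\psi$ solves $\Delta f=(n+1)f$. It is positive by the maximum principle, and $|\nabla^kf|\le C_kf$ by elliptic estimates. Put $s=\log f$. The three tensors are $O(e^{-s})$ and have bounded derivatives of all orders. Interpolation finishes the proof. ∎

For large $s$ put $\nu=\nabla s/|\nabla s|$ and
$$D_XZ=\nabla_XZ-\langle Z,\nu\rangle\nabla_X\nu+\langle Z,\nabla_X\nu\rangle\nu .$$
This connection preserves $h$ and $\nu$. We use orthonormal frames with $e_0=\nu$. The indices $a,b$ run from $1$ to $n$.

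When discussing boundary values, we regard symmetric tensors as endomorphisms. Call a smooth symmetric tensor $\varphi$ *slow* if it extends continuously to $\overline M$ and $|D\varphi|+|D^2\varphi|=O(e^{-s/2})$.

By the conformal change formula and the proof of Lemma 1,
$$D=\bar\nabla-d\log\rho\otimes\mathrm{id}+O(e^{-s/2}),$$
where the error is measured in $C^1$. The middle term acts trivially on endomorphisms. So smooth symmetric endomorphisms that are $C^2$ on $\overline M$ are slow. Their boundary values approximate bounded measurable data in $L^2$, and continuous data uniformly, with control of the supremum norm.

Set
$$I_R(w)=\int_{\{R\le s\le R+1\}}|w|^2e^{-ns},\qquad [\![w]\!]=\limsup_{R\to\infty}I_R(w)^{1/2}.$$
Then $I_R(w)\le C\sup|w|^2$. A metric $g$ near $h$ has a boundary value exactly when $[\![u-u_N]\!]=0$ for some bounded measurable $u_N$ on $N$, extended along the collar. For such extensions, $[\![u_N]\!]$ is comparable to $\|u_N\|_{L^2(N)}$.

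**Constants.** We will fix numbers $\Lambda,\sigma,K$, then a large $s_0$, then a small upper bound for $\delta$. The constants $c,C>0$ never depend on $\delta$, on the radius $R$, or on time.

## 3. A gauge adapted to the boundary

For a symmetric tensor $k$ put
$$\alpha=k_{00},\qquad\beta_a=k_{0a},\qquad\tau=k_{aa},\qquad P=\alpha-\tau/n,$$
$$Y(k)=\chi(s)\big(2\beta_ae_a+\tfrac43P\nu\big).$$
Here $0\le\chi\le1$ is a fixed cutoff, supported where $\nu$ is defined and equal to $1$ for large $s$. With $u=g^{-1}-h^{-1}$, consider the modified flow
$$\partial_tg=-2(\mathrm{Ric}_g+ng)+\mathcal L_Vg,\qquad V=W+Y(u).\tag{2}$$
It has the form in (S2). Its linearization at $u=0$ is
$$\partial_tu=Lu-\mathcal L_{Y(u)}h.\tag{3}$$
Until Section 7, $\delta$-solutions are solutions of (2).

Where $\chi=1$, let $G_{ab}=\delta_{ab}+u_{ab}$. With $\beta,P,\tau$ computed from $u$, define
$$A=\frac{nG}{\operatorname{tr}G}-I,\qquad \mathbf b=(\beta,P,\tau),\qquad U=(A,\mathbf b),\qquad z=(\mathbf b,DU).$$
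The map $u\mapsto U$ is a $D$-parallel change of fibre coordinates near $0$. Note that $\mathbf b$ is linear in $u$ and $|u(\nu)|\le C|\mathbf b|$.

**Lemma 2.** For large $s$, equation (2) reads
$$\partial_tU=\operatorname{div}(g^{-1}DU)+\mathcal N(A,z)+\mathcal E(p,U,DU),\tag{4}$$
where the divergence uses $\nabla$ on the derivative index and $D$ on the values. Here $\mathcal N$ is a fixed smooth function of the frame components, and:

1. $\mathcal E(p,0,0)=0$, and the derivative of $\mathcal E$ in $(U,DU)$ is $O(e^{-s/2})$.
2. For all small $A$, we have $\mathcal N(A,0)=0$, and the $A$-component of $\mathcal N$ is $O(|z|^2)$.
3. The linear map $\ell=\partial_z\mathcal N(0,0)$ has components $\ell_A=0$ and
$$\begin{aligned}
(\ell_\beta)_a&=-2D_0\beta_a-(n-1)\beta_a+\tfrac23D_aP-2D_bA_{ab},\\
\ell_P&=-\tfrac83D_0P-(2n-\tfrac83)P-4D_a\beta_a,\\
\ell_\tau&=-2n\tau-\tfrac{8n}3P .
\end{aligned}$$

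*Proof.* Write $\nabla$ in terms of $D$. The lower order terms of the equation become a universal smooth function of $(U,DU)$ and the components of $\mathrm{Rm},\nabla\nu,\nabla^2\nu$. By Lemma 1, these components differ by $O(e^{-s/2})$ from their values in the model
$$h=ds^2+e^{2s}\sum_a(dy^a)^2 .$$
Define $\mathcal N$ by the model values. Since $U=0$ solves both equations, statement 1 follows. We now work in the model, where the frame $e_0=\partial_s$, $e_a=e^{-s}\partial_{y^a}$ is $D$-parallel.

*Statement 2.* A 1-jet with $z=0$ is the jet of a metric $ds^2+e^{2s}\gamma_{ab}dy^ady^b$ with $\gamma$ constant and $\operatorname{tr}\gamma^{-1}=n$. This metric is hyperbolic and has $W=Y=\operatorname{div}u=0$. Hence $\mathcal N(A,0)=0$.

Consider the scalar operator
$$\square=\partial_t-\Delta_g-V=\partial_t-g^{ij}\nabla_i\nabla_j-Y.$$
It differs from $\partial_t-\operatorname{div}(g^{-1}\nabla\,\cdot)$ by a vector field of size $O(|z|)$. It therefore suffices to show $\square A=O(|z|^2)$.

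Bochner's formula along (2) is
$$\square\langle df,df'\rangle_g=2n\langle df,df'\rangle_g+\langle d\square f,df'\rangle_g+\langle df,d\square f'\rangle_g-2\langle\nabla^gdf,\nabla^gdf'\rangle_g .$$
We use upper indices for components in the coordinates $(s,y)$. Since $\nabla dy^a=-(ds\otimes dy^a+dy^a\otimes ds)$ and $Y(y^a)=2g^{0a}$, we have
$$\square y^a=0.$$
Put $\Sigma^a=\nabla^gdy^a+ds\otimes dy^a+dy^a\otimes ds$. It vanishes on jets with $z=0$, so $e^s|\Sigma^a|=O(|z|)$. Bochner's formula gives
$$\square g^{ab}=(2n+4g^{00})g^{ab}+4\langle ds,dg^{ab}\rangle_g+4g^{0a}g^{0b}-2\langle\Sigma^a,\Sigma^b\rangle_g.$$
For $G_{ab}=e^{2s}g^{ab}$ this becomes
$$\square G_{ab}=(2n+2\square s)G_{ab}+4\beta_a\beta_b-2e^{2s}\langle\Sigma^a,\Sigma^b\rangle_g .$$
As a function of $G$, $A$ is homogeneous of degree zero, so its differential annihilates the first term. The chain rule gives $\square A=O(|z|^2)$.

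*Statement 3.* In the model, $\nabla_0=D_0$ and
$$\begin{aligned}
(\nabla_ck)_{00}&=D_c\alpha-2\beta_c,\\
(\nabla_ck)_{0a}&=D_c\beta_a-k_{ca}+\alpha\delta_{ca},\\
(\nabla_ck)_{ab}&=D_ck_{ab}+\delta_{ca}\beta_b+\delta_{cb}\beta_a
\end{aligned}$$
for $1\le c\le n$. Also $Lk=\Delta k+2k-2(\operatorname{tr}k)h$. With $\Delta$ now acting on component functions, we obtain
$$\begin{aligned}
(Lk)_{00}&=\Delta\alpha-4D_a\beta_a-2n\alpha,\\
(Lk)_{0a}&=\Delta\beta_a+2D_a\alpha-2D_bk_{ab}-(n+1)\beta_a,\\
(Lk)_{ab}&=\Delta k_{ab}+2(D_a\beta_b+D_b\beta_a)-2\tau\delta_{ab}.
\end{aligned}$$
The corresponding components of $\mathcal L_Yh$ are
$$2D_0Y_0,\qquad D_0Y_a-Y_a+D_aY_0,\qquad D_aY_b+D_bY_a+2Y_0\delta_{ab}.$$
Substituting $Y_a=2\beta_a$ and $Y_0=\frac43P$ in (3) gives the stated formulas. ∎

Define the positive definite quadratic form
$$E(U)=\Lambda|A|^2+|\beta|^2+\tfrac18P^2+\Lambda^{-1}\tau^2,$$
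and let $\langle\cdot,\cdot\rangle_E$ be its bilinear form.

**Lemma 3.** For large $\Lambda$, every 1-jet $(U,DU)$ satisfies
$$\sum_iE(D_iU)-\langle U,\ell(z)\rangle_E\ge c|z|^2 .$$

*Proof.* The terms involving only $\beta$ and $P$ sum to
$$\begin{aligned}
&|D_0\beta+\beta|^2+\sum_{a,b}\big(D_a\beta_b+\tfrac14P\delta_{ab}\big)^2+\tfrac18\big(D_0P+\tfrac43P\big)^2\\
&\quad+\tfrac18\sum_a\big(D_aP-\tfrac83\beta_a\big)^2+\big(n-\tfrac{26}9\big)|\beta|^2+\big(\tfrac{3n}{16}-\tfrac59\big)P^2 .
\end{aligned}$$
For $n\ge3$ the last two coefficients are at least $1/9$ and $1/144$. So this expression is positive definite in $(\beta,P,D\beta,DP)$.

The remaining terms are
$$\Lambda|DA|^2+2\beta_aD_bA_{ab}+\Lambda^{-1}\big(|D\tau|^2+2n\tau^2+\tfrac{8n}3P\tau\big).$$
They are bounded below by
$$\tfrac\Lambda2|DA|^2+\Lambda^{-1}(|D\tau|^2+n\tau^2)-C\Lambda^{-1}(|\beta|^2+P^2).$$
Take $\Lambda$ large. ∎

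## 4. The interior estimate

**Lemma 4.** There is $\sigma\in(0,1)$ such that the difference $w=u-\tilde u$ of two $\delta$-solutions satisfies, for $R\ge1$ and $t_0\le T$,
$$\int_{\{s\le R\}}e^{-2\sigma s}|w(T)|^2\le Ce^{nR-c(T-t_0)}\sup|w(t_0)|^2+Ce^{(n-2\sigma)R}\sup_{[t_0,T]}I_R(w).\tag{5}$$

*Proof.* The tensor $w$ solves (3) up to a second order linear operator whose coefficients are $O(\delta)$ in $C^1$. Multiply $w$ by a cutoff equal to $1$ for $s\le R$ and to $0$ for $s\ge R+1$. The product $w_1$ satisfies
$$\partial_tw_1=Lw_1-\mathcal L_{Y(w_1)}h+\operatorname{div}f_1+f_0,$$
$$|f_0|+|f_1|\le C\delta(|w_1|+|\nabla w_1|)+C|w|\mathbf 1_{\{R\le s\le R+1\}}.$$

Solve $(\partial_t-\Delta+n)X=Y(w_1)$ with $X(t_0)=0$, and put $k=w_1+\mathcal L_Xh$. The source has compact support, so $X$ and $k$ lie in all $L^2$ Sobolev spaces. Since $h$ is Einstein, $L(\mathcal L_Xh)=\mathcal L_{\Delta X-nX}h$. Hence
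$$\partial_tk=Lk+\operatorname{div}f_1+f_0,\qquad (\partial_t-\Delta+n)X=Y(k)-Y(\mathcal L_Xh).$$

Both equations are coercive in $H^1$. For the first, this follows from strict stability and bounded curvature. For the second,
$$\langle Y(\mathcal L_Xh),X\rangle=\chi\Big[2X_a(\nabla_0X_a+\nabla_aX_0)+\tfrac83X_0\big(\nabla_0X_0-\tfrac1n\nabla_aX_a\big)\Big].$$
Its absolute value is at most $\sqrt{10}\,|X||\nabla X|$, because $\max\{8,\frac{64}9(1+\frac1n)\}<10$. Since $10<4n$, it is strictly dominated by $|\nabla X|^2+n|X|^2$.

Coercivity persists for the norm $\|\cdot\|$ of $L^2(e^{-2\sigma s}dv)$ if $\sigma$ is small. With $f^2=\|f_0\|^2+\|f_1\|^2$, we get
$$\begin{aligned}
\tfrac d{dt}\|k\|^2&\le-c\|k\|^2+Cf^2,\\
\tfrac d{dt}\|X\|^2&\le-c(\|X\|^2+\|\nabla X\|^2)+C\|k\|^2,\\
\tfrac d{dt}\|w_1\|^2&\le-\|\nabla w_1\|^2-\|w_1\|^2+C(\|k\|^2+\|\nabla X\|^2+f^2).
\end{aligned}$$
The last line is the ordinary energy estimate combined with $w_1=k-\mathcal L_Xh$.

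For a small fixed $\theta>0$, the quantity $\mathcal F=\|k\|^2+\theta\|X\|^2+\theta^2\|w_1\|^2$ therefore satisfies
$$\mathcal F'\le-c(\mathcal F+\|\nabla w_1\|^2)+Cf^2.$$
For small $\delta$, this gives $\mathcal F'\le-c\mathcal F+Ce^{(n-2\sigma)R}I_R(w)$. Integration in time proves (5). ∎

From now on put $\mu=n-\sigma$, so that $e^{(n-2\sigma)R}e^{-\mu R}=e^{-\sigma R}$.

## 5. Estimates near infinity

### 5.1. Pointwise inequalities

Let $\mathcal H=\partial_t-\operatorname{div}(g^{-1}\nabla\,\cdot)$. For a $\delta$-solution, (4) gives
$$\mathcal HE(U)=2\langle U,\mathcal N+\mathcal E\rangle_E-2g^{ij}\langle D_iU,D_jU\rangle_E.$$
By Lemma 2, $|\langle U,\mathcal N-\ell(z)\rangle_E|\le C\delta|z|^2$. Lemma 3 then yields, on $\{s\ge s_0\}$,
$$\mathcal HE(U)\le-c|z|^2+Ce^{-s/2}E(U).\tag{6}$$
These constants do not depend on $s_0$.

Let $\varphi=(A_\varphi,0)$ be slow, with $|\varphi|\le C\delta$. Since $\ell_A=0$, the same computation gives
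$$\mathcal HE(U-\varphi)\le-c|z|^2+C_\varphi e^{-s/2}.\tag{7}$$

For barriers we use
$$\mathcal He^{-\kappa s}=\big(\kappa(n-\kappa)+O(\delta+e^{-s/2})\big)e^{-\kappa s}\ge ce^{-\kappa s},\qquad\kappa\in\{\tfrac14,\mu\}.\tag{8}$$

### 5.2. A weight

Given $R\ge s_0+1$ and $T$, let $\vartheta(r,t)$, for $t\le T$, solve
$$\vartheta_t+\vartheta_{rr}-n\vartheta_r=0,\qquad\vartheta(r,T)=\operatorname{sech}(\mu(r-R)).$$
It is the convolution of the terminal value with a Gaussian of mean $n(T-t)$ and variance $2(T-t)$. Thus $\int\vartheta\,dr\le C$, $|\vartheta_r|\le n\vartheta$, $|\vartheta_{rr}|\le n^2\vartheta$, and
$$\vartheta\le2e^{\kappa(r-R)-\kappa(n-\kappa)(T-t)}\qquad(0\le\kappa\le\mu).\tag{9}$$

Put $\omega=e^{-ns}\vartheta(s,t)$. Its gradient is parallel to $\nu$. By Lemma 1, for $s\ge s_0$,
$$|\nabla\omega|\le3n\omega,\qquad|\partial_t\omega+\Delta\omega|\le C_*e^{-s/2}\omega,$$
where $C_*$ depends only on $h$. Let $\zeta(s)$ be the square of a cutoff equal to $0$ for $s\le s_0$ and to $1$ for $s\ge s_0+1$. Put $\Omega_0=\{s\le s_0+1\}$.

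Suppose that bounded functions $F,\mathcal G\ge0$, a bounded vector field $J$ and a constant $a_0\ge0$ satisfy, on $\{s\ge s_0\}$,
$$\partial_tF-\Delta F-\operatorname{div}J+3n|\langle J,\nu\rangle|+C_*e^{-s/2}F\le-\mathcal G+a_0e^{-s/2}.\tag{10}$$
Multiply by $\zeta\omega$ and integrate by parts. Use (9) with $\kappa=\mu$ for the cutoff terms, and with $\kappa=1/4$ for the last term. This gives
$$\int\zeta\omega F\Big|_{T}+\int_{t_0}^T\!\!\int\zeta\omega\mathcal G\le\int\zeta\omega F\Big|_{t_0}+Ce^{-\mu R}\sup(F+|J|)+Ca_0e^{-R/4},\tag{11}$$
where the supremum is over $\{s_0\le s\le s_0+1\}\times[t_0,T]$.

For bounded $w$ we have $I_R(w)\le C\int\zeta\omega(T)|w|^2$. Moreover, for fixed $R$ and $t_0$,
$$\limsup_{T\to\infty}\int\zeta\omega(t_0)|w|^2\le C[\![w]\!]^2,\tag{12}$$
because $\vartheta(\cdot,t_0)$ has bounded mass and tends to zero locally.

Take $F=E(U)$ and $J=u\nabla F$. Then $|\langle J,\nu\rangle|\le C\delta|z|^2$. So (6) implies (10) with $\mathcal G=c|z|^2$ and $a_0=C\delta^2$. Hence
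$$\int_0^T\!\!\int\zeta\omega|z|^2\le C\delta^2.$$

Next, pair the equation $\partial_tU=\operatorname{div}(g^{-1}DU)+O(|z|+\delta e^{-s/2})$ with $\zeta\omega\,\partial_tU$. Since $|\nabla\omega|+|\partial_t\omega|\le C\omega$, we obtain
$$\int\zeta\omega|\partial_tU|^2+\frac d{dt}\int\zeta\omega g^{ij}\langle D_iU,D_jU\rangle\le C\int\zeta\omega(|z|^2+\delta^2e^{-s})+C\delta^2\int_{\Omega_0}\omega.$$
Integration in time and (9) give
$$\int_0^T\!\!\int\zeta\omega|\partial_tu|^2\le C\delta^2.\tag{13}$$

Finally, take $F=E(U-\varphi)$ and $J=u\nabla F$. Then (7), (11) and (12) give, for a global $\delta$-solution,
$$\limsup_{T\to\infty}I_R(U(T)-\varphi)\le C[\![U(t_0)-\varphi]\!]^2+C_\varphi e^{-R/4}.\tag{14}$$

### 5.3. Differences of solutions

**Lemma 5.** The difference $w$ of two $\delta$-solutions satisfies
$$I_R(w(T))\le C\int\zeta\omega|w|^2\Big|_{t_0}+Ce^{-\mu R}\sup_{[t_0,T]}\|w\|^2_{C^1(\Omega_0)}.\tag{15}$$

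*Proof.* We may work with $w=U-\tilde U$, which is comparable to $u-\tilde u$ pointwise and in $C^1$. Put $z_w=z-\tilde z$ and $Z=|z|+|\tilde z|$. We multiply $E(w)$ by a function of the Lyapunov functions, in the spirit of Jäger–Kaul [8].

By Lemma 2, the expression $\mathcal N(A,z)-\mathcal N(\tilde A,\tilde z)-\ell(z_w)$ has $A$-component $O(Z|z_w|+Z^2|w|)$ and $\mathbf b$-component $O(\delta|z_w|+Z|w|)$. Subtract the two equations (4), and apply Lemma 3 to $w$. This gives
$$\partial_tE(w)=\Delta E(w)+\operatorname{div}J_1+S,$$
where
$$J_1=u\nabla E(w)+2\langle w,(u-\tilde u)D\tilde U\rangle_E,\qquad S\le-c|z_w|^2+C(Z^2+e^{-s/2})|w|^2.$$
Since $u(\nu)$ is linear in $\mathbf b$,
$$|J_1|\le C|w|(|z_w|+Z|w|),\qquad|\langle J_1,\nu\rangle|\le CZ|w||z_w|.$$

Let $\psi=1+K(E(U)+E(\tilde U))-e^{-s/4}$, where $K\delta\le1$. For small $\delta$ and large $s_0$ we have $\frac12\le\psi\le2$ and $\Delta e^{-s/4}\le-\frac12e^{-s/4}$. So (6) gives
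$$\partial_t\psi\le\Delta\psi+\operatorname{div}J_2-cKZ^2-ce^{-s/4},$$
where $J_2=K(u\nabla E(U)+\tilde u\nabla E(\tilde U))$. Also
$$|J_2|+|\nabla\psi|\le C(Z+e^{-s/4}),\qquad|\langle J_2,\nu\rangle|\le CZ^2.$$

Put $F=\psi E(w)$ and $J=\psi J_1+E(w)J_2$. The product rule gives
$$\begin{aligned}
\partial_tF-\Delta F-\operatorname{div}J\le{}&\psi S-c(KZ^2+e^{-s/4})E(w)\\
&-\langle\nabla\psi,2\nabla E(w)+J_1\rangle-\langle\nabla E(w),J_2\rangle .
\end{aligned}$$
By Young's inequality, the left side of (10) is at most
$$C(Z^2+e^{-s/2})|w|^2-c(KZ^2+e^{-s/4})|w|^2,$$
with $c,C$ independent of $K$ and $s_0$. Choose $K$, and then $s_0$, large. Then (10) holds with $\mathcal G=a_0=0$, and (11) gives (15). ∎

Taking difference quotients in time shows that (5) and (15) also hold for $w=\partial_tu$.

### 5.4. An estimate for vector fields

**Lemma 6.** Let $\|g-h\|_{C^1}\le C\delta$. Let $X$ be a vector field, bounded in $C^2$, with
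$$|g^{ij}\nabla_i\nabla_jX-nX|\le C\delta(|X|+|\nabla X|)+q.$$
Then, for $\eta=1/(2n+2)$ and $R\ge s_0+1$,
$$\int e^{-ns-\eta|s-R|}(|X|^2+|\nabla X|^2)\le C\int e^{-ns-\eta|s-R|}q^2 .$$

*Proof.* Choose a smooth nondecreasing function $m$, equal to $0$ on $(-\infty,s_0]$, to $n-\eta$ on $[s_0+1,R]$, and to $n+\eta$ on $[R+1,\infty)$. Put $\varpi=\exp(-\int_0^sm)$. Then $|\nabla\varpi|\le C\varpi$ and
$$\Delta\varpi/\varpi\le m(m-n)+Ce^{-s_0/2}\le1.$$
Pairing with $\varpi X$ and integrating by parts gives
$$\int\varpi\big(|\nabla X|^2+(n-\tfrac12)|X|^2\big)\le C\delta\int\varpi(|X|^2+|\nabla X|^2)+\int\varpi q|X|.$$
The claim follows, since $\varpi$ is comparable to $e^{\eta R}e^{-ns-\eta|s-R|}$. ∎

## 6. Long-time behaviour of the modified flow

Let $u$ solve (2) with $\|u(0)\|_{C^k}\le C_k\epsilon_0$ for all $k$.

**Proposition 7.** If $\epsilon_0$ is small, then $u$ exists for all time and $\|u(t)\|_{C^k}\le C'_k\epsilon_0$.

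*Proof.* Suppose $u$ is a $\delta$-solution on $[0,T]$, and let $m=\sup_{\Omega_0\times[0,T]}|u|$. By (8), both $1+e^{-s/4}$ and $e^{-\mu s}$ are supersolutions of $\mathcal H-Ce^{-s/2}$ on $\{s\ge s_0\}$. So (6) and the maximum principle give
$$|u|^2\le C\epsilon_0^2+Cm^2e^{-\mu s}.\tag{16}$$
In particular $I_R(u)\le C\epsilon_0^2+Cm^2e^{-\mu R}$. Apply (5) with $\tilde u=0$, and use (S3) for $t\ge1$ and (S2) for $t\le1$. For all large $R$,
$$m^2\le Ce^{nR}\epsilon_0^2+Ce^{-\sigma R}m^2 .$$
Fix $R$ with $Ce^{-\sigma R}\le\frac12$. Then $m\le C\epsilon_0$, and (16) gives $\sup|u|\le C\epsilon_0$, with $C$ independent of $T$. If $C\epsilon_0<\delta/2$, a continuity argument and (S2) finish the proof. ∎

From now on we may take $\delta=C\epsilon_0$.

**Proposition 8.** On each compact set $\Omega$, for $t\ge1$,
$$|\partial_tg|+|\mathrm{Ric}_g+ng|\le C_\Omega\,\epsilon_0\,t^{-1/2}.$$

*Proof.* Let $v=\partial_tu$ and $Q(t)=\|v(t)\|^2_{C^1(\Omega_0)}$. Average (15) over $t_0\in[T/2,T]$ and use (13):
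$$I_R(v(T))\le C\delta^2/T+Ce^{-\mu R}\sup_{[T/2,T]}Q .\tag{17}$$
Insert this in (5), with $t_0=T/2$, and use (S3). For $T\ge4$ and large $R$,
$$Q(T)\le Ce^{nR}\delta^2/T+Ce^{-\sigma R}\sup_{[T/4,T]}Q .$$
Fix $R$ with $Ce^{-\sigma R}\le1/8$. Then
$$\sup_{t\le T}tQ(t)\le C\delta^2+\tfrac12\sup_{t\le T}tQ(t),$$
so $Q(T)\le C\delta^2/T$. By (17) and (S3), $I_R(v(T))+I_R(\nabla v(T))\le C\delta^2/T$ uniformly in $R$. Likewise, every derivative of $v(T)$ is $O(\delta T^{-1/2})$ on compact sets.

As in [5], apply the Bianchi operator $\operatorname{div}_g-\frac12d\operatorname{tr}_g$ to (2). It annihilates $\mathrm{Ric}_g+ng$, so
$$\Delta_gV+\mathrm{Ric}_g(V)=\big((\operatorname{div}_g-\tfrac12d\operatorname{tr}_g)\partial_tg\big)^\sharp .$$
Lemma 6 applies with $q=C(|v|+|\nabla v|)$ and $R=s_0+1$. With interior elliptic estimates, it gives $\|V(T)\|_{C^1(\Omega)}\le C_\Omega\delta T^{-1/2}$. Equation (2) now bounds $\mathrm{Ric}_g+ng$. ∎

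### Evolution of boundary values

In the model of Lemma 2, both (1) and (2) preserve the tensors with constant frame components. Each therefore restricts to an $O(n)$-equivariant ordinary differential equation. Denote its flow by $\mathcal S_t$. It acts pointwise on tensors near $N$.

The flow $\mathcal S_t$ preserves the conformal class of $g|_{\nu^\perp}$. Indeed, in the coordinates $(x,y)$ with $x=e^{-s}$, such a metric is $x^{-2}$ times a constant metric. It therefore has constant curvature. The gauge vector field has constant frame components, so it commutes with each $\partial_{y^a}$. Its Lie derivative thus multiplies $g|_{\nu^\perp}$ by a scalar.

For (2), Lemmas 2 and 3 show that $E$ is nonincreasing along $\mathcal S_t$. Also
$$\dot{\mathbf b}=\ell(\mathbf b,0)+O(\delta|\mathbf b|),$$
and the linear part is triangular with negative diagonal. So $\mathbf b$ decays exponentially. Consequently
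$$\mathcal S_tU\longrightarrow(A_{\mathfrak c},0)\tag{18}$$
uniformly for small $U$. Here $\mathfrak c=[\gamma]$ is the conformal class of $g|_{\nu^\perp}$, and $I+A_{\mathfrak c}=n\gamma^{-1}/\operatorname{tr}\gamma^{-1}$.

**Lemma 9.** Let $u$ be a solution of (1) as in (S1), or a $\delta$-solution of (2). If $u(0)$ has boundary value $u_N$, then $u(t)$ has boundary value $\mathcal S_tu_N$. If $u(0)$ is continuous on $\overline M$, so is $u(t)$.

*Proof.* Fix a finite time interval and a small slow tensor $\varphi$. Then $\mathcal S_t\varphi$ is slow. By the reduction to the model in Lemma 2, which also applies to (1), it solves the flow up to $O_\varphi(e^{-s/2})$. Its first two covariant derivatives are bounded by $1$ on some region $\{s\ge s_1(\varphi)\}$.

On that region $w=u-\mathcal S_t\varphi$ satisfies
$$|\partial_tw-g^{ij}\nabla_i\nabla_jw|\le C(|w|+|\nabla w|+|\nabla w|^2)+C_\varphi e^{-s/2}.$$
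Since $|w|$ is small,
$$(\partial_t-g^{ij}\nabla_i\nabla_j)|w|^2\le-|\nabla w|^2+C|w|^2+C_\varphi e^{-s/2}.\tag{19}$$

Integrate against $e^{-ns}\operatorname{sech}(s-R)$ times the square of a cutoff at $s_1$. The terms from integration by parts are absorbed using $|\nabla u|\le1+|\nabla w|$. Gronwall's inequality, followed by $R\to\infty$, gives
$$[\![w(t)]\!]\le Ce^{Ct}[\![w(0)]\!],$$
with $C$ independent of $\varphi$. Letting $\varphi|_N\to u_N$ in $L^2$ proves the first claim.

For the second, compare (19) with $e^{C't}(a_0+C''e^{-s/2})$, where $a_0>\limsup_{s\to\infty}|w(0)|^2$ and $C''$ is large. This gives $\limsup_{s\to\infty}|w(t)|^2\le e^{C't}a_0$. Now let $\varphi|_N\to u_N$ uniformly. ∎

**Proposition 10.** Suppose $u(0)$ has a boundary value with conformal infinity $\mathfrak c$. Then $u(t)$ converges in $C^\infty_{\rm loc}$ to a stationary solution $u_\infty$, whose metric is Einstein. The limit has boundary value $(A_{\mathfrak c},0)$ and depends only on $\mathfrak c$. If $u(0)$ is continuous on $\overline M$, then so is $u_\infty$, and the convergence is uniform.

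*Proof.* By Propositions 7 and 8, every sequence of times tending to infinity has a subsequence along which $u$ converges. The limit $u_\infty$ is a stationary $\delta$-solution and is Einstein. By (14),
$$[\![U_\infty-\varphi]\!]\le C[\![U(t_0)-\varphi]\!]$$
for every $t_0$ and every small slow $\varphi=(A_\varphi,0)$. Let $t_0\to\infty$, using Lemma 9 and (18). Then let $A_\varphi|_N\to A_{\mathfrak c}$ in $L^2$. This shows that $U_\infty$ has boundary value $(A_{\mathfrak c},0)$.

Let $w$ be the difference of two stationary $\delta$-solutions with the same boundary value. Letting $T\to\infty$ in (15), and using (12), gives $I_R(w)\le Ce^{-\mu R}$. Letting $T\to\infty$ in (5) then gives
$$\int_{\{s\le R\}}e^{-2\sigma s}|w|^2\le Ce^{-\sigma R}.$$
Hence $w=0$. So the whole flow converges, and the limit depends only on $\mathfrak c$.

In the continuous case, (7), (8) and the maximum principle give
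$$\limsup_{s\to\infty}\ \sup_{t\ge t_0}|U(t)-\varphi|\le C\sup_N|U(t_0)-\varphi| .$$
By Lemma 9 and (18), the right side is arbitrarily small for suitable $t_0$ and $\varphi$. Together with local convergence, this proves uniform convergence and continuity of the limit. ∎

## 7. Proofs of the theorems

### Return to the DeTurck gauge

Solve (1) on $[0,1]$ by (S1). Let $g'(t)$, $t\ge0$, solve (2) with $g'(0)=g(1)$, and let $u$ be its inverse-metric perturbation. Following the harmonic map description of DeTurck's trick [6], solve
$$\partial_t\Phi=g'^{ij}(\nabla d\Phi)_{ij}+d\Phi(Y(u)),\qquad\Phi_0=\mathrm{id}.$$
Here $\nabla d\Phi$ is the Hessian of $\Phi$ as a map $(M,h)\to(M,h)$.

The right side equals the tension field of $\Phi:(M,g')\to(M,h)$ plus $d\Phi(V)$. So, while $\Phi_t$ is a diffeomorphism,
$$\partial_t\Phi\circ\Phi^{-1}=-W(\Phi_*g')+\Phi_*V .$$
It follows that $g(1+t):=(\Phi_t)_*g'(t)$ solves (1).

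Write $\Phi_t=\exp X(t)$. The Jacobi operator of the identity map is $\Delta-n$, so the equation becomes
$$\partial_tX=g'^{ij}\nabla_i\nabla_jX-nX+Y(u)+B(u,X,\nabla X).\tag{20}$$
Here $B$ is uniformly smooth, vanishes to second order at the origin, and satisfies $B(u,0,0)=0$.

### Proof of Theorem A

**(a)** While $X$ is small in $C^1$,
$$(\partial_t-g'^{ij}\nabla_i\nabla_j)|X|^2\le-2|X|^2+C|Y(u)|^2.\tag{21}$$
Thus $|X|\le C\epsilon_0$ by Proposition 7, and parabolic estimates give $\|X\|_{C^k}\le C_k\epsilon_0$. By continuity these bounds hold for all time. Each $\Phi_t$ is uniformly $C^1$-close to the identity, hence a diffeomorphism. This proves (a).

**(b)** The local estimate follows from Proposition 8, since $\Phi_t$ moves points a bounded distance. On hyperbolic space, (1) commutes with isometries. The estimate at one point therefore gives the same estimate at every point.

For general $M$, suppose $|\mathrm{Ric}_g+ng|(p_j,t_j)\ge a_0>0$ with $t_j\to\infty$. By the local estimate, $p_j$ leaves every compact set. So $(M,h,p_j)$ converges to hyperbolic space. By (a), the flows $g(t_j+\cdot)$ subconverge to an eternal solution of (1) there, with bounded derivatives and within $C\epsilon_0$ of the hyperbolic metric.

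For small $\epsilon$, the hyperbolic estimate applies to this solution starting at any time $-T$. It gives $a_0\le CT^{-1/2}$ for all large $T$, a contradiction.

**(c) and (d)** Let $(u,X)$ and $(\tilde u,\tilde X)$ be two pairs as above, and put $\xi=X-\tilde X$. Equation (20) gives
$$(\partial_t-g'^{ij}\nabla_i\nabla_j)|\xi|^2\le-2|\xi|^2+C|u-\tilde u|^2.$$
For small $|\kappa|$ we have $g'^{ij}\nabla_i\nabla_je^{\kappa s}\le e^{\kappa s}$. So, for small $\kappa\ge0$,
$$\sup_Me^{-\kappa s}|\xi(T)|^2\le Ce^{-(T-t_0)}+C\sup_{M\times[t_0,T]}e^{-\kappa s}|u-\tilde u|^2.\tag{22}$$

Apply (22) to a solution and its time translates, and use Proposition 10. With $\kappa>0$, it shows that $X(t)$ converges locally to some $X_\infty$. With $\kappa=0$, it gives uniform convergence in case (d). Derivatives converge by interpolation. Applied to two flows with the same $u_\infty$, (22) shows that $X_\infty$ depends only on $u_\infty$.

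By Lemma 9, $g(1)$ has the same conformal infinity $\mathfrak c$ as $g_0$. Hence $g(t)$ converges to the Einstein metric $g_{\mathfrak c}=(\Phi_\infty)_*g'_\infty$, which depends only on $\mathfrak c$. The constant flow shows that $g_{[\hat h]}=h$.

The metric $g_{\mathfrak c}$ is stationary for (1), so $W$ is a bounded Killing field for it. Then $\Delta_{g_{\mathfrak c}}W=nW$, and the maximum principle gives $W=0$.

It remains to identify the conformal infinity of $g_{\mathfrak c}$. The boundary value of $u_\infty$ has $\mathbf b=0$, so $[\![Y(u_\infty)]\!]=0$. Apply Lemma 6 to the stationary form of (20) and let $R\to\infty$. This gives $[\![X_\infty]\!]=[\![\nabla X_\infty]\!]=0$. Since
$$|g'_\infty-g_{\mathfrak c}|=|\Phi_\infty^*g_{\mathfrak c}-g_{\mathfrak c}|\le C(|X_\infty|+|\nabla X_\infty|),$$
the two metrics have the same boundary value.

In case (d), $Y(u_\infty)\to0$ at infinity. The stationary form of (21), with barriers $a_0+C(a_0)e^{-\kappa s}$ for arbitrary $a_0>0$, gives $X_\infty\to0$ at infinity. By interpolation $\nabla X_\infty\to0$ as well. So $\rho^2g_{\mathfrak c}$ is continuous on $\overline M$.

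**(e)** The tensor $w=g-h$ satisfies
$$\partial_tw=Lw+\operatorname{div}O(|w||\nabla w|)+O(|w|^2+|\nabla w|^2),$$
and $|w|\le C\epsilon$ for all time by (a). The energy estimate, justified by cutoffs as in [7, §2], gives $\frac d{dt}\|w\|_{L^2}^2\le-\lambda\|w\|^2_{L^2}$ for small $\epsilon$. Now apply (S3).

**Non-convergence.** Put $g^{(0)}=h$. By (d), there is a stationary metric $g^{(1)}\ne h$ arbitrarily close to $h$, with $\rho^2g^{(1)}$ continuous on $\overline M$. For smooth data with uniformly bounded derivatives, the maximum principle shows that the difference $w$ of two flows satisfies
$$\sup e^{-s}|w(t)|^2\le e^{Ct}\sup e^{-s}|w(0)|^2.\tag{23}$$

Start with $g_{0,1}=g^{(1)}$. Suppose $g_{0,j}$ equals $g^{(j\bmod2)}$ near infinity. By (d), its flow is within $2^{-j}$ of $g^{(j\bmod2)}$ at some time $T_j\ge j$. Choose $R_j\ge R_{j-1}+1$ with $e^{CT_j-R_j}\le2^{-j}$. Use a cutoff to define $g_{0,j+1}$, equal to $g_{0,j}$ for $s\le R_j$ and to $g^{((j+1)\bmod2)}$ for $s\ge R_j+1$.

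The limit $g_0$ agrees with $g_{0,j}$ on $\{s\le R_j\}$. By (23), its flow has both $g^{(0)}$ and $g^{(1)}$ as subsequential limits. ∎

### Proof of Theorem B

Choose continuous metrics $\gamma_j\to\gamma$ in $L^2(N)$ with $\sup|\gamma_j-\hat h|\le C\|\gamma-\hat h\|_{L^\infty}$. Let $\theta_j(\rho)$ be a dyadic partition of unity near $\rho=0$, supported in the collar. Put
$$g_0=h+\rho^{-2}\sum_j\theta_j(\rho)(\gamma_j-\hat h).$$
This metric is continuous on $M$, has conformal infinity $[\gamma]$, and satisfies $\sup|g_0-h|\le C\|\gamma-\hat h\|_{L^\infty}$. Theorem A(a),(c) give existence and the estimates. If $\gamma$ is continuous, take $\gamma_j=\gamma$ and use (d).

Any metric with the stated properties is a stationary solution of (1), with bounded derivatives by interior estimates. By Theorem A(c) it equals $g_{[\gamma]}$. ∎

## References

1. E. Bahuaud, *Ricci flow of conformally compact metrics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011), 813–835.
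2. E. Bahuaud, J. M. Lee, *Low regularity Poincaré–Einstein metrics*, arXiv:1701.01481.
3. R. Bamler, *Stability of symmetric spaces of noncompact type under Ricci flow*, Geom. Funct. Anal. 25 (2015); arXiv:1011.4267.
4. O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).
5. C. R. Graham, J. M. Lee, *Einstein metrics with prescribed conformal infinity on the ball*, Adv. Math. 87 (1991), 186–225.
6. R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).
7. X. Hu, D. Ji, Y. Shi, *Volume comparison of conformally compact manifolds with scalar curvature $R\ge-n(n-1)$*, arXiv:1309.5430.
8. W. Jäger, H. Kaul, *Uniqueness and stability of harmonic maps and their Jacobi fields*, Manuscripta Math. 28 (1979).
9. K. Kröncke, L. Yudowitz, *Dynamical stability and instability of Poincaré–Einstein manifolds*, arXiv:2312.13011.
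10. J. M. Lee, *The spectrum of an asymptotically hyperbolic Einstein manifold*, Comm. Anal. Geom. 3 (1995), 253–271.
11. J. M. Lee, *Fredholm operators and Einstein metrics on conformally compact manifolds*, Mem. Amer. Math. Soc. 183 (2006), no. 864.
12. H. Li, H. Yin, *On stability of the hyperbolic space form under the normalized Ricci flow*, Int. Math. Res. Not. (2010), 2903–2924.
13. J. Qing, Y. Shi, J. Wu, *Normalized Ricci flows and conformally compact Einstein metrics*, arXiv:1106.0372.
14. O. Schnürer, F. Schulze, M. Simon, *Stability of hyperbolic space under Ricci flow*, Comm. Anal. Geom. 19 (2011).
15. M. Simon, *Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature*, Comm. Anal. Geom. 10 (2002).
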